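\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\E{\mathbb{E}}
\def\Ent{\mathbb{H}}
\def\VC{\mathrm{VC}}
\def\tw{\mathrm{tw}}
\def\e{\epsilon}
\def\bt{\mathbf{t}}
\setlist[enumerate]{label=\normalfont(\roman*)}

\begin{document}

\title{Localization and the Ramsey numbers of degenerate hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $k$-uniform hypergraph whose skeleton is $d$-degenerate has Ramsey number linear in its number of vertices $n$. We determine how the constant of proportionality grows with $d$. For $k\geq 3$, the $q$-colour Ramsey number is at most $\tw_k(O(d))n$, which is optimal for $q\geq 4$. When $k=3$ this is new even for hypergraphs of bounded degree, where it closes the gap between an upper bound of Conlon, Fox and Sudakov and a lower bound of Brada\v{c}, Fox and Sudakov. If the skeleton has bounded chromatic number, the bound becomes $2^{O(d^{k-1})}n$, which is optimal for every $q\geq 2$. For graphs we obtain $2^{O(d^2)}n$, in place of the doubly exponential constant in Lee's proof of the Burr--Erd\H{o}s conjecture.

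We also prove a density version, and use a localized packing lemma to show that its exponent falls from $k-1$ to $k-2$, up to logarithmic factors, in hosts of bounded $\VC_{k-1}$-dimension.
\end{abstract}

\maketitle

\section{Introduction}

The Ramsey number $r(F;q)$ of a $k$-uniform hypergraph, or \emph{$k$-graph}, $F$ is the least $N$ such that every $q$-colouring of the $k$-subsets of an $N$-set contains a monochromatic copy of $F$. A graph is \emph{$d$-degenerate} if each of its subgraphs has a vertex of degree at most $d$. Burr and Erd\H{o}s \cite{BE} conjectured that such graphs have linear Ramsey numbers, and this was proved by Lee \cite{Lee}.

\begin{theorem}[Lee]\label{thm:lee}
There is a constant $C$ such that if $F$ is a $d$-degenerate $\ell$-colourable graph on $n$ vertices, and $n$ is large in terms of $d$ and $\ell$, then $r(F;2)\leq 2^{d2^{C\ell}}n$.
\end{theorem}

Since $\ell$ may be as large as $d+1$, the constant here is in general doubly exponential in $d$. The known lower bounds are singly exponential.

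The \emph{skeleton} of a $k$-graph $F$ is the graph joining two vertices whenever they lie in a common edge of $F$. Fox, Sankar, Simkin, Zhou and Zhou \cite{FSSZZ} extended Lee's theorem by showing that $k$-graphs with $d$-degenerate skeleton have linear Ramsey numbers. The correct size of the constant was left open, even in the more restrictive setting of maximum degree $\Delta$. Write $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. Conlon, Fox and Sudakov \cite{CFS09} proved that if $F$ has $n$ vertices and maximum degree $\Delta$, then
\[
r(F;q)\leq \tw_3(O_q(\Delta\log\Delta))\,n\ \ (k=3),\qquad r(F;q)\leq \tw_k(O_{k,q}(\Delta))\,n\ \ (k\geq 4).
\]
Brada\v{c}, Fox and Sudakov \cite{BFS} constructed, for all $k\geq 3$ and $n\geq\Delta$, such $k$-graphs with $r(F;4)\geq \tw_k(c_k\Delta)n$. This leaves a gap when $k=3$. Moreover, when the skeleton is $\ell$-colourable, the bounds in \cite{CFS09,FSSZZ} involve a power of $\Delta$ or $d$ which grows with $\ell$.

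The goal of this paper is to close these gaps. Let $r_j(s;q)$ denote the $q$-colour Ramsey number of the complete $j$-graph on $s$ vertices, so that $r_1(s;q)=q(s-1)+1$.

\begin{theorem}[Ramsey numbers of degenerate hypergraphs]\label{thm:main}
For every $k\geq 2$ there is a constant $C_k$ with the following property.

Let $q\geq 2$, $d\geq 1$ and $\ell\geq k$, and set $m=r_{k-1}(2\ell;q)$. If $F$ is a $k$-graph on $n$ vertices whose skeleton is $d$-degenerate and $\ell$-colourable, then
\[
r(F;q)\leq q^{C_km^kd^{k-1}/\ell}\,n.
\]
\end{theorem}

We may always take $\ell=\max\{k,d+1\}$. Furthermore, $m\leq 2q\ell$ when $k=2$, and $m\leq \tw_{k-1}(O_{k,q}(\ell))$ when $k\geq 3$ by \cite{ER}. This gives the following.

\begin{corollary}[Growth of the constant]\label{cor:main}
Let $F$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $k\geq 3$, then $r(F;q)\leq \tw_k(O_{k,q}(d))\,n$.
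\item For every $k\geq 2$, we have $r(F;q)\leq 2^{O_{k,\ell,q}(d^{k-1})}n$.
\item If $k=2$, then $r(F;q)\leq q^{O(q^2\ell d)}n$. In particular, $r(F;q)\leq 2^{O_q(d^2)}n$.
\end{enumerate}
\end{corollary}

A $k$-graph of maximum degree $\Delta$ has a $(k-1)\Delta$-degenerate skeleton. Thus (i) removes the factor $\log\Delta$ above, and by \cite{BFS} it is optimal for all $k\geq 3$ and $q\geq 4$. Part (ii) is optimal for all $q\geq 2$ (see Proposition \ref{prop:lower}). Part (iii) improves Theorem \ref{thm:lee} by one exponential, and extends to degenerate graphs the bound $2^{O_q(\ell\Delta)}n$ proved by Fox and Sudakov \cite{FS} under a maximum degree hypothesis.

Our approach has a loose parallel in the localized packing lemma of Terry and Wolf \cite{TW} for sets of bounded $\VC_2$-dimension. Their insight is that one short list of representatives can serve an entire family, provided each member is examined on cells of its own choosing. Here the family consists of the possible images of the neighbourhood of a vertex of $F$. Each image determines a cell of candidate vertices, and we find a single list of representatives, valid for all colour classes of $F$ at once, such that the cells containing it are large. Earlier proofs treat the colour classes in successive rounds of dependent random choice, with losses that compound from one round to the next.

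Our second result uses a hypergraph form of the packing lemma of \cite{TW}. The relevant dimension is defined in Subsection \ref{ss:vc}.

\begin{theorem}[Density version]\label{thm:density}
Let $H$ be a $k$-graph on $[\ell]$. Let $G$ be a $k$-graph on $N$ vertices such that a uniformly random map $[\ell]\to V(G)$ is a homomorphism from $H$ with probability at least $\gamma>0$. Let $F$ be a $k$-graph on $n$ vertices which has a $d$-degenerate skeleton and a homomorphism to $H$. Then $G$ contains a copy of $F$ provided that either
\begin{enumerate}
\item $N\geq 2^{Cd^{k-1}/\gamma}n$, where $C=C(H)$; or
\item $k\geq 3$, $\VC_{k-1}(G)\leq s$ and $N\geq 2^{Cd^{k-2}\log^2(2d)/\gamma}n$, where $C=C(H,s)$.
\end{enumerate}
\end{theorem}

Neither power of $d$ can be lowered. When $F$ is a balanced blow-up of $H$, part (i) is the recent theorem of Mubayi \cite{Mub} that $G$ contains such a blow-up with parts of order $(\log N)^{1/(k-1)}$, and we claim no novelty for that case. Our counting estimates for blow-ups are versions of his result. We prove them directly because we need to track the dependence on the number of parts.

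For graphs of unbounded chromatic number we do not reach the lower bound, and the following remains open (see the discussion in \cite{Lee}).

\begin{conjecture}
Every $d$-degenerate graph $F$ on $n$ vertices satisfies $r(F;2)\leq 2^{O(d)}n$.
\end{conjecture}

The paper is organized as follows. Section \ref{sec:prelim} sets up notation and gives the lower bounds. In Section \ref{sec:embed} we prove a sufficient condition for a host to contain $F$. We verify this condition for a colour class in Section \ref{sec:ramsey}, proving Theorem \ref{thm:main}, and for dense hosts in Section \ref{sec:density}, proving Theorem \ref{thm:density}. Two auxiliary proofs are deferred to the appendices.

\section{Preliminaries}\label{sec:prelim}

Throughout, $V$ is a set of size $N$, logarithms are to base $2$, and $\Ent$ denotes Shannon entropy. For $x\in V^h$ and $e\subseteq[h]$, we write $x_e=(x_i)_{i\in e}$.

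\subsection{Hosts and arrays}

A \emph{host} is a set $G\subseteq V^k$ which is invariant under permuting the coordinates. We regard $k$-graphs on $V$ as hosts, but a host may also contain tuples with repeated entries. A \emph{homomorphism} from a $k$-graph to $G$ is a map sending every edge to a member of $G$, and a \emph{copy} is an injective homomorphism. Note that a proper $\ell$-colouring of the skeleton of $F$ is a homomorphism from $F$ to the complete $k$-graph $K_\ell$.

\begin{definition}[Arrays]
An \emph{array of shape} $\bt=(t_1,\ldots,t_h)$ is a tuple $A=(A_1,\ldots,A_h)$ of \emph{blocks} $A_i\in V^{t_i}$. We write $a\in A_i$ if $a$ is an entry of $A_i$. Each $\alpha\in[t_1]\times\cdots\times[t_h]$ selects a \emph{transversal} $A_\alpha\in V^h$. For $g:V^h\to[0,\infty)$, let
\[
\Phi_{\bt}(g)=\E_A\prod_\alpha g(A_\alpha),
\]
where $A$ is a uniformly random array. For $S\subseteq V^h$, let $\Phi_{\bt}(S)=\Phi_{\bt}(1_S)$.
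\end{definition}

The following form of the triangle inequality is standard (see \cite{Hat} for $h=2$). We recall the proof in Appendix \ref{app:box}.

\begin{fact}[Convexity]\label{fact:box}
The functional $\Phi_{\bt}$ is increasing and convex on non-negative functions.
\end{fact}

\begin{definition}[Good arrays]
Let $H$ be a $k$-graph on $[\ell]$ and $G$ a host. An array of shape $(t,\ldots,t)$ with $\ell$ blocks is \emph{good} if all its transversals are homomorphisms from $H$ to $G$. Let $\rho_t(H,G)$ be the probability that a uniformly random array is good.
\end{definition}

We write $H-i$ for the result of deleting from $H$ the vertex $i$ and all edges containing it. Clearly $\rho_t(H,G)\leq\rho_t(H-i,G)\leq 1$.

\subsection{$\VC_{k-1}$-dimension}\label{ss:vc}

The \emph{link} of $x\in V$ in a host $G$ is $G_x=\{y\in V^{k-1}:(x,y)\in G\}$.

\begin{definition}[$\VC_{k-1}$-dimension]
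We let $\VC_{k-1}(G)$ be the largest $s$ for which there are $s$-sets $B_2,\ldots,B_k\subseteq V$ such that every subset of $B=B_2\times\cdots\times B_k$ equals $G_x\cap B$ for some $x\in V$.
\end{definition}

We need the following consequence of the generalized Sauer--Shelah lemma of Chernikov, Palac\'in and Takeuchi \cite[Proposition 3.9]{CPT}.

\begin{fact}[Few traces]\label{fact:sauer}
For all $k\geq 2$ and $s$ there is $m\geq 2$ such that if $\VC_{k-1}(G)\leq s$ and $B$ is a product of $k-1$ sets of size at most $m$, then there are at most $2^{m^{k-1}/4}$ sets of the form $G_x\cap B$.
\end{fact}

\subsection{Lower bounds}

Let $F^k_{b,n}$ be the complete $k$-partite $k$-graph with $k-1$ parts of size $b$ and one part of size $n$. Its skeleton is $(k-1)b$-degenerate and $k$-colourable.

\begin{proposition}[The exponents are optimal]\label{prop:lower}
Fix $k,q\geq 2$ and $b\geq 1$, and let $n\to\infty$.
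\begin{enumerate}
\item With probability tending to $1$, a random $q$-colouring of the $k$-subsets of a set of size $\lfloor q^{b^{k-1}}n/6\rfloor$ contains no monochromatic $F^k_{b,n}$.
\item If $k\geq 3$, there is a $k$-graph $G$ on $\lfloor 2^{b^{k-2}}n/6\rfloor$ vertices with $\VC_{k-1}(G)\leq 1$ which contains no $F^k_{b,n}$, and such that $\rho_1(K_\ell,G)\geq 2^{-\binom{\ell}{k-1}}-o(1)$ for any fixed $\ell\geq k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), fix a colour and $k-1$ disjoint $b$-sets. The number of vertices completely joined to them in that colour is binomial with mean at most $n/6$, so it reaches $n$ with probability at most $2^{-n}$. There are only polynomially many choices to consider.

For (ii), let $R$ be a random $(k-1)$-graph of density $1/2$, and let $G$ consist of the $k$-cliques of $R$. A copy of $F^k_{b,n}$ in $G$ gives a copy of $F^{k-1}_{b,n}$ in $R$, which is excluded by (i). The bound on $\rho_1$ follows by counting $\ell$-cliques in $R$.

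Suppose that some box $B$ with sides of size $2$ witnesses $\VC_{k-1}(G)\geq 2$. Since $B$ lies in a link, every tuple in $B$ is an edge of $R$. Choose $y\in B$ and $x$ with $G_x\cap B=B\setminus\{y\}$. Any $k-2$ entries of $y$ also occur in another point of $B$, and hence form an edge of $R$ with $x$. Thus $(x,y)\in G$, a contradiction.
\end{proof}

\section{A sufficient condition for embedding}\label{sec:embed}

In this section we prove Proposition \ref{prop:embed}, which reduces the task of finding $F$ to that of counting good arrays whose shape does not depend on $n$.

Fix a host $G$, a $k$-graph $H$ on $[\ell]$, and a $k$-graph $F$ on $n$ vertices with $d$-degenerate skeleton, together with a homomorphism $\kappa$ from $F$ to $H$. A \emph{face} is a subset of an edge of $F$, and neighbours are taken in the skeleton. Set
\[
D=4d,\qquad t=4D=16d,\qquad \lambda=\frac{\rho_t(H,G)}{\max_i\rho_t(H-i,G)},
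\]
where we assume that $\rho_t(H,G)>0$. Thus $\rho_t(H,G)\leq\lambda\leq 1$.

We begin with a decomposition of $F$ taken from \cite{Lee}.

\begin{lemma}[Levels]\label{lem:levels}
There is a partition $V(F)=L_1\cup L_2\cup\cdots$ such that $|L_i|\leq 2^{1-i}n$ and every vertex of $L_i$ has at most $D$ neighbours in $\bigcup_{j\geq i}L_j$.
\end{lemma}

\begin{proof}
Let $U_1=V(F)$, and let $U_{i+1}$ consist of the vertices of $U_i$ with more than $D$ neighbours in $U_i$. The degrees within $U_i$ sum to at most $2d|U_i|$, so $|U_{i+1}|\leq|U_i|/2$. Take $L_i=U_i\setminus U_{i+1}$.
\end{proof}

The non-empty sets $L_i\cap\kappa^{-1}(j)$ will be called \emph{classes}. Order them by decreasing $i$, breaking ties by $j$, and let $Q_v$ be the set of neighbours of $v$ in earlier classes. Then $|Q_v|\leq D$. The vertices of a face lie in distinct classes, so if $v$ is the last of them, the others belong to $Q_v$.

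\begin{definition}[Cells]\label{def:cell}
Let $A$ be an array with $\ell$ blocks of size $t$, let $v\in V(F)$, and let $\phi:Q_v\to V$. The \emph{cell} $C_v(\phi)$ is the set of $x\in V$ with the following property. Whenever $\sigma\subseteq Q_v$ and $\sigma\cup\{v\}$ is a face, $e$ is an edge of $H$ containing $\kappa(\sigma\cup\{v\})$, and $a_j\in A_j$ for each $j\in e\setminus\kappa(\sigma\cup\{v\})$, the $k$-tuple formed by $x$, the $\phi(y)$ with $y\in\sigma$, and the $a_j$ lies in $G$.

Let $\eta_v(\phi)=|C_v(\phi)|/N$. We say that $\phi$ is \emph{represented} if every entry of $A_{\kappa(v)}$ lies in $C_v(\phi)$.
\end{definition}

The crucial feature of this definition is that $C_v(\phi)$ does not depend on the block $A_{\kappa(v)}$. Each block can therefore act as a random test for the cells defined by the others. This gives a simultaneous form of the two-sided dependent random choice of \cite{AKS,KS,Lee}. Put
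\[
P=(D+1)\ell^{D+1}2^{(D+1)^{k-1}}\quad\text{and}\quad\beta=(\lambda/P)^{1/t}\leq 1.
\]

\begin{lemma}[One list of representatives]\label{lem:rep}
There is a good array $A$ such that for every $v\in V(F)$,
\begin{equation}\label{eq:moment}
M_v:=N^{-|Q_v|}\sum_{\phi\ \mathrm{represented}}\eta_v(\phi)^{-t}\leq\beta^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be uniformly random, fix $v$, and let $i=\kappa(v)$. Given the blocks other than $A_i$, the cell $C_v(\phi)$ is determined, and $\phi$ is represented with probability $\eta_v(\phi)^t$. The conditional expectation of $M_v$ is therefore at most $1$. If $A$ is good, then the blocks other than $A_i$ form a good array for $H-i$. Consequently
\[
\E[M_v\mid A\text{ is good}]\leq\frac{\rho_t(H-i,G)}{\rho_t(H,G)}\leq\frac1\lambda.
\]

Enumerate $Q_v$. As a function of $A$, the quantity $M_v$ depends only on $|Q_v|$, on the values of $\kappa$ on $Q_v\cup\{v\}$, and on which sets $\sigma\subseteq Q_v$ form a face with $v$. Such sets have size at most $k-1$, so there are at most $P$ distinct functions $M_v$. Their sum is at most $P/\lambda=\beta^{-t}$ for some good array.
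\end{proof}

We can now state the main result of this section. Its proof is a variant of Lee's random greedy process \cite{Lee}, which was adapted to hypergraphs in \cite{FSSZZ}.

\begin{proposition}[Sufficient condition for embedding]\label{prop:embed}
There is an absolute constant $C_0$ such that $G$ contains a copy of $F$ whenever
\[
N\geq C_0\,d^5\ell^3\,2^{(5d)^{k-2}}\lambda^{-2/t}\,n.
\]
\end{proposition}

\begin{proof}
Since $P^{2/t}\leq 2\ell\,2^{(5d)^{k-2}}$, for large enough $C_0$ the hypothesis gives
\begin{equation}\label{eq:size}
N\geq 500\ell^2\beta^{-2}n\quad\text{and}\quad N^{D+1}\exp(-N^{1/4}/4)<1/2.
\end{equation}
Fix the array $A$ from Lemma \ref{lem:rep}.

We first reserve disjoint sets $V_W\subseteq V$ for the classes $W$. For $W\subseteq L_i$, let $p_W=2^{-i/2}/(3\ell)$. These numbers sum to less than $1$, and $p_W\geq 1/(5\ell\sqrt n)$ because $2^{1-i}n\geq 1$. Independently for each $x\in V$, place $x$ in at most one of the sets $V_W$, choosing $V_W$ with probability $p_W$. Call the outcome \emph{balanced} if
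\[
|C_v(\phi)\cap V_W|\geq p_W\eta_v(\phi)N/2
\]
for all classes $W$, all $v\in W$ and all represented $\phi:Q_v\to V$.

By (\ref{eq:moment}), every represented $\phi$ has $\eta_v(\phi)\geq\beta N^{-D/t}=\beta N^{-1/4}$. Hence $p_W\eta_v(\phi)N\geq 2N^{1/4}$ by (\ref{eq:size}). There are at most $N^{D+1}$ pairs $(v,\phi)$, so by Chernoff's bound and (\ref{eq:size}) the outcome is balanced with probability greater than $1/2$.

If the outcome is balanced, we build a map $\psi:V(F)\to V$ one class at a time. On reaching a class $W$, write $C_v=C_v(\psi|_{Q_v})$ and $\eta_v=\eta_v(\psi|_{Q_v})$ for $v\in W$, and list the vertices of $W$ in increasing order of $\eta_v$. Let $v$ be the $r$th vertex in the list. If $|C_v\cap V_W|<2r$, we \emph{abort}. Otherwise we choose $\psi(v)$ uniformly from the unused vertices of $C_v\cap V_W$.

The process maintains the following property.
\begin{itemize}
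\item[$(*)$] If $\sigma$ is a face on which $\psi$ is defined, $e\supseteq\kappa(\sigma)$ is an edge of $H$, and $a_j\in A_j$ for each $j\in e\setminus\kappa(\sigma)$, then the $\psi(y)$ with $y\in\sigma$ and the $a_j$ form a tuple in $G$.
\end{itemize}
Indeed, $(*)$ holds for $\sigma=\emptyset$ because $A$ is good, and it holds for a face with last vertex $v$ because $\psi(v)\in C_v$. Applying $(*)$ to the edges of $F$, we see that if the process finishes then $\psi$ is a copy of $F$.

Property $(*)$ also shows that $\psi|_{Q_v}$ is represented whenever the class $W$ of $v$ is reached. Since at least half of $C_v\cap V_W$ is unused when $v$ is embedded, balance gives
\begin{equation}\label{eq:step}
\Pr[\psi(v)=x\mid\text{the past}]\leq\frac{4\cdot 1_{V_W}(x)}{p_W\eta_vN}\qquad\text{for all }x\in V.
\end{equation}

Let $R_v$ be the event that the outcome is balanced and the class of $v$ is reached. Let $X_v=1/\eta_v$ on $R_v$, and $X_v=0$ otherwise. From now on, expectations are over both the sets $V_W$ and the process.

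\begin{claim}\label{cl:compare}
For all $v\in V(F)$ and $\phi:Q_v\to V$,
\[
\E\Big[1_{R_v}\,1[\psi|_{Q_v}=\phi]\prod_{y\in Q_v}\frac{\eta_y}{4}\Big]\leq N^{-|Q_v|}.
\]
\end{claim}

\begin{proof}
We may assume that $\phi$ is injective. Write $W(y)$ for the class of $y$, and condition on the sets $V_W$. At each stage of the process, form a product with one factor for each $y\in Q_v$. This factor is $1_{V_{W(y)}}(\phi(y))$ until $y$ is embedded, and is $1[\psi(y)=\phi(y)]\,p_{W(y)}\eta_yN/4$ afterwards. By (\ref{eq:step}), the product is a non-negative supermartingale. Therefore
\[
\E\Big[1_{R_v}\prod_{y\in Q_v}1[\psi(y)=\phi(y)]\frac{p_{W(y)}\eta_yN}{4}\Big]\leq\E\prod_{y\in Q_v}1_{V_{W(y)}}(\phi(y))=\prod_{y\in Q_v}p_{W(y)},
\]
where the equality uses the injectivity of $\phi$.
\end{proof}

\begin{claim}\label{cl:moment}
For all $v\in V(F)$, we have $\E X_v^D\leq K:=(2/\beta)^{2D}$.
\end{claim}

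\begin{proof}
We use induction along the order of the classes. On $R_v$ we have $\eta_yX_y=1$ for all $y\in Q_v$, so by Cauchy--Schwarz,
\[
\E X_v^D\leq\Big(\E\Big[X_v^{2D}\prod_{y\in Q_v}\frac{\eta_y}4\Big]\Big)^{1/2}\Big(\E\prod_{y\in Q_v}4X_y\Big)^{1/2}.
\]
By Claim \ref{cl:compare}, the first expectation is at most
\[
N^{-|Q_v|}\sum_{\phi\ \mathrm{represented}}\eta_v(\phi)^{-2D}\leq M_v^{1/2}\leq\beta^{-2D},
\]
where we used $t=4D$. By H\"older's inequality and the induction hypothesis, the second is at most $4^DK^{|Q_v|/D}\leq 4^DK$. Thus $\E X_v^D\leq(2/\beta)^DK^{1/2}=K$.
\end{proof}

In particular, $\E X_v\leq 4/\beta^2$. Suppose the process aborts at the $r$th vertex $v$ of a class $W$. Then $p_W\eta_vN/2<2r$, so $X_v>p_WN/(4r)$. The same inequality holds for the vertices listed before $v$, and hence $\sum_{u\in W}X_u>p_WN/4$. By Markov's inequality, the probability of ever aborting is at most
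\[
\sum_W\frac{16|W|}{\beta^2p_WN}\leq\frac{96\ell n}{\beta^2N}\sum_{i\geq 1}2^{-i/2}<\frac12,
\]
by Lemma \ref{lem:levels} and (\ref{eq:size}). With positive probability, then, the outcome is balanced and the process finishes.
\end{proof}

\section{Ramsey numbers of degenerate hypergraphs}\label{sec:ramsey}

To deduce Theorem \ref{thm:main}, we need a colour class with many good arrays. We shall make one $k$-set of blocks monochromatic at a time. The next lemma allows us to do so at a cost that depends only on the sizes of those blocks. Its proof localizes to the cell cut out by the remaining blocks, and then averages over cells.

\begin{lemma}[Localization]\label{lem:glue}
Let $\bt=(t_1,\ldots,t_h)$, let $\emptyset\neq e\subseteq[h]$, and set $p=\prod_{i\notin e}t_i$. Let $\pi$ be a probability distribution on a finite set $\Omega$, let $c:V^e\to\Omega$, and let $g_w:V^h\to[0,\infty)$ for $w\in\Omega$. Define $g(x)=\pi(w)^{1/p}g_w(x)$, where $w=c(x_e)$. Then
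\[
\Phi_{\bt}(g)\leq\sum_{w\in\Omega}\pi(w)\Phi_{\bt}(g_w).
\]
\end{lemma}

\begin{proof}
Fix the blocks $A_i$ with $i\notin e$. For $y\in V^e$, let $\tilde g(y)$ be the product of $g(y,z)$ over the $p$ transversals $z$ of these blocks, and define $\tilde g_w$ in the same way. Then $\tilde g(y)=\pi(w)\tilde g_w(y)$ for $w=c(y)$, so $\tilde g\leq\sum_w\pi(w)\tilde g_w$. By Fact \ref{fact:box},
\[
\Phi_{\bt_e}(\tilde g)\leq\sum_w\pi(w)\Phi_{\bt_e}(\tilde g_w).
\]
Averaging over the fixed blocks gives the result.
\end{proof}

Take $\Omega=[q]$ with the uniform distribution, and let $g_w$ be the indicator function of $\{x\in S:c(x_e)=w\}$ for some $S\subseteq V^h$. Then $g=q^{-1/p}1_S$, so there is a colour $w$ with
\begin{equation}\label{eq:colour}
\Phi_{\bt}(\{x\in S:c(x_e)=w\})\geq q^{-\prod_{i\in e}t_i}\,\Phi_{\bt}(S).
\end{equation}

We feed (\ref{eq:colour}) into the argument of Erd\H{o}s and Rado \cite{ER}, with blocks in place of vertices as in \cite{CFS11}.

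\begin{proposition}[Many monochromatic arrays]\label{prop:mono}
Let $h\geq k$, $t\geq 1$ and $m=r_{k-1}(h;q)$. For every symmetric colouring $c:V^k\to[q]$, some colour class $G$ satisfies $\rho_t(K_h,G)\geq q^{-2m^kt^k}$.
\end{proposition}

\begin{proof}
For $j=0,\ldots,m$ in turn, we choose a colour $\chi(\sigma)$ for each $(k-1)$-subset $\sigma$ of $[j]$ not yet coloured. Given these colours, let $S_j$ be the set of $(x_1,\ldots,x_j,z)\in V^{j+1}$ such that for every such $\sigma\subseteq[j]$,
\[
c(x_\sigma,z)=\chi(\sigma)\quad\text{and}\quad c(x_\sigma,x_b)=\chi(\sigma)\ \text{ whenever }\max\sigma<b\leq j.
\]
Let $\bt^j=(t,\ldots,t,(m+1-j)t)$, with $j+1$ entries. Thus $S_0=V$ and $\Phi_{\bt^0}(S_0)=1$.

Suppose that $S_j$ has been defined and $j<m$. Let $S'$ be the set of $(x_1,\ldots,x_{j+1},z)$ such that both $(x_1,\ldots,x_j,x_{j+1})$ and $(x_1,\ldots,x_j,z)$ lie in $S_j$. Splitting the last block of an array into pieces of sizes $t$ and $(m-j)t$ shows that $\Phi_{\bt^{j+1}}(S')=\Phi_{\bt^j}(S_j)$. Now consider in turn each $(k-1)$-set $\sigma\subseteq[j+1]$ containing $j+1$. Apply (\ref{eq:colour}) with $e=\sigma\cup\{j+2\}$, and let $\chi(\sigma)$ be the colour obtained. Each application loses a factor of at most $q^{mt^k}$, and the set that remains at the end is $S_{j+1}$.

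There are $\binom m{k-1}$ applications in all, so $\Phi_{\bt^m}(S_m)\geq q^{-2m^kt^k}$. By the choice of $m$, there is an $h$-set $I\subseteq[m]$ on whose $(k-1)$-subsets $\chi$ is constant. Let $G$ be the corresponding colour class. If all transversals of an array lie in $S_m$, then its blocks indexed by $I$ form a good array for $K_h$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a $q$-colouring of the $k$-subsets of $V$, and extend it to $V^k$ by giving colour $1$ to the tuples with repeated entries. Let $t=16d$, let $G$ be the colour class given by Proposition \ref{prop:mono} with $h=2\ell$, and write $\rho_j=\rho_t(K_j,G)$. Then
\[
\prod_{j=\ell+1}^{2\ell}\frac{\rho_j}{\rho_{j-1}}\geq\rho_{2\ell}\geq q^{-2m^kt^k},
\]
so some $j$ with $\ell<j\leq 2\ell$ satisfies $\rho_j/\rho_{j-1}\geq q^{-2m^kt^k/\ell}$.

We apply Proposition \ref{prop:embed} with $H=K_j$, for which $\lambda=\rho_j/\rho_{j-1}$. It gives a copy of $F$ in $G$ as long as
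\[
N\geq C_0\,d^5(2\ell)^3\,2^{(5d)^{k-2}}q^{4m^kt^{k-1}/\ell}\,n.
\]
Since $m\geq 2\ell$, the right-hand side is at most $q^{C_km^kd^{k-1}/\ell}n$ for a suitable $C_k$. The copy is injective, so it is monochromatic in the original colouring.
\end{proof}

\section{Localized packing and dense hosts}\label{sec:density}

For Theorem \ref{thm:density} we are not free to choose the colours, so we need to control a typical part of a partition rather than the best one. Lemma \ref{lem:glue} gives this as well.

\begin{proposition}[Typical parts contain many arrays]\label{prop:entropy}
Let $c_1,\ldots,c_r$ be functions on $V^h$, and let $e_1,\ldots,e_r\subseteq[h]$ be non-empty. Suppose that on each fibre of $(c_1,\ldots,c_{j-1})$, the function $c_j$ agrees with a function of $x_{e_j}$. Let $B(x)$ be the fibre of $(c_1,\ldots,c_r)$ containing $x$, and let $\Phi=\Phi_{(t,\ldots,t)}$. Then for uniformly random $x\in V^h$,
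\[
\E\log\frac1{\Phi(B(x))}\leq\sum_{j=1}^rt^{|e_j|}\,\Ent(c_j(x)).
\]
\end{proposition}

\begin{proof}
Let $\pi_j$ be the distribution of $c_j(x)$. Note that $\Phi(B(x))>0$, as every block of an array may be constant. For each fibre $B$ of $(c_1,\ldots,c_j)$, define
\[
g_B(x)=1_B(x)\,\Phi(B(x))^{-1/t^h}\prod_{i>j}\pi_i(c_i(x))^{t^{|e_i|-h}}.
\]
We claim that $\Phi(g_B)\leq 1$. When $j=r$, equality holds. To pass from $j$ to $j-1$, let $B$ be a fibre of $(c_1,\ldots,c_{j-1})$. Apply Lemma \ref{lem:glue} with $e=e_j$, $\pi=\pi_j$ and $g_w=g_{B\cap\{c_j=w\}}$, where $g_\emptyset=0$. The resulting function is $g_B$, and the claim follows.

The case $j=0$ gives a positive function $g$ on $V^h$ with $\Phi(g)\leq 1$. By Jensen's inequality, $0\geq\log\Phi(g)\geq t^h\,\E\log g(x)$, which is the stated bound.
\end{proof}

In a host of bounded $\VC_{k-1}$-dimension, membership is almost decided by a few questions which each involve only $k-1$ coordinates. By Proposition \ref{prop:entropy}, such questions are cheaper by a factor of $t$.

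\begin{definition}[Cylinder partitions]
A \emph{cylinder partition} of $V^k$ of \emph{depth} $r$ is the partition into the fibres of a sequence $c_1,\ldots,c_r:V^k\to\{0,1\}$, where for each $j$ there is $i_j\in[k]$ such that $c_j$ is determined by $c_1,\ldots,c_{j-1}$ and the coordinates other than $x_{i_j}$. A set has \emph{depth at most $r$} if it is a union of parts of such a partition.
\end{definition}

\begin{proposition}[Localized packing]\label{prop:packing}
If $\VC_{k-1}(G)\leq s$ and $0<\e\leq 1/2$, then there is a set $Y\subseteq V^k$ of depth $O_{k,s}(\log^2(1/\e))$ with $|G\triangle Y|\leq\e N^k$.
\end{proposition}

This is a hypergraph counterpart of \cite[Theorem 1.1]{TW}, a qualitative form of which goes back to Chernikov and Towsner \cite{CT}. To see the connection, fix $x_1$. The questions with $i_j\neq 1$ cut the link $G_{x_1}$ into cells depending on $x_1$, while those with $i_j=1$ are drawn from a single list which is independent of $x_1$.

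We deduce Proposition \ref{prop:packing} from the following lemma, which is proved in Appendix \ref{app:weak}.

\begin{lemma}[Constant error]\label{lem:weak}
Let $\VC_{k-1}(G)\leq s$ and $\Lambda\geq 2$. If $\mu$ is a probability distribution on $V^k$ with $\mu(x)\leq\Lambda N^{-k}$ for all $x$, then there is a set $Y$ of depth $O_{k,s}(\log\Lambda)$ with $\mu(G\triangle Y)\leq 1/4$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:packing}]
We use the minimax argument from Impagliazzo's hard-core lemma \cite{Imp}. Let $\Lambda=2/\e$. By Lemma \ref{lem:weak} and the minimax theorem, there is a random set $Y$ of depth $O_{k,s}(\log\Lambda)$ such that $\E\mu(G\triangle Y)\leq 1/4$ for every $\mu$ as in the lemma.

Let $Z$ be the set of $x$ with $\Pr[x\in G\triangle Y]>1/4$. Then $|Z|<\e N^k/2$, since otherwise we could take $\mu$ to be uniform on $Z$. Let $Y^*$ be the majority vote of $T$ independent copies of $Y$, where $T=O(\log\Lambda)$ is odd. By Hoeffding's inequality, we can choose $T$ so that each $x\notin Z$ lies in $G\triangle Y^*$ with probability at most $\exp(-T/8)\leq\e/2$. Some outcome $Y^*$ then has the required properties.
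\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $t=16d$, write $e(H)$ for the number of edges of $H$, and let $S\subseteq V^\ell$ be the set of homomorphisms from $H$ to $G$. Thus $|S|\geq\gamma N^\ell$ and $\Phi(S)=\rho_t(H,G)$.

Suppose that $c_1,\ldots,c_r$ are as in Proposition \ref{prop:entropy} and that $S$ is a union of their fibres. We have $\Phi(B(x))\leq\Phi(S)$ for $x\in S$, and $\Phi(B(x))\leq 1$ for all $x$. Hence
\begin{equation}\label{eq:cost}
\gamma\log\frac1{\rho_t(H,G)}\leq\sum_jt^{|e_j|}\Ent(c_j).
\end{equation}

For (i), use the functions $1_G(x_e)$ for $e\in H$. The right-hand side of (\ref{eq:cost}) is then at most $e(H)t^k$.

For (ii), let $Y$ be given by Proposition \ref{prop:packing} with $\e=1/t$. For each $e\in H$, use the $O(\log^2t)$ functions defining $Y$, evaluated at $x_e$, followed by $1_{G\triangle Y}(x_e)$. Together these determine $1_G(x_e)$. Each function of the first kind contributes at most $t^{k-1}$ to (\ref{eq:cost}). The last has entropy $O(t^{-1}\log t)$, and so contributes $O(t^{k-1}\log t)$. The total is $O_{H,s}(t^{k-1}\log^2t)$.

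As $\lambda\geq\rho_t(H,G)$, we obtain $\log\lambda^{-2/t}=O_H(d^{k-1}/\gamma)$ in case (i), and $\log\lambda^{-2/t}=O_{H,s}(d^{k-2}\log^2(2d)/\gamma)$ in case (ii). Proposition \ref{prop:embed} completes the proof.
\end{proof}

\appendix

\section{Proof of Fact \ref{fact:box}}\label{app:box}

Monotonicity is clear. Let $T=t_1\cdots t_h$. We claim that for non-negative functions $g_\alpha$,
\begin{equation}\label{eq:holder}
\E_A\prod_\alpha g_\alpha(A_\alpha)\leq\prod_\alpha\Phi_{\bt}(g_\alpha)^{1/T}.
\end{equation}
Write $\alpha=(j,\alpha')$ with $j\in[t_1]$, and let $A'=(A_2,\ldots,A_h)$. By H\"older's inequality, the left-hand side equals
\[
\E_{A'}\prod_{j=1}^{t_1}\E_x\prod_{\alpha'}g_{j,\alpha'}(x,A'_{\alpha'})\leq\prod_{j=1}^{t_1}\Big(\E_{A'}\Big(\E_x\prod_{\alpha'}g_{j,\alpha'}(x,A'_{\alpha'})\Big)^{t_1}\Big)^{1/t_1}.
\]
Each expectation over $A'$ on the right has the form of the left-hand side of (\ref{eq:holder}), with functions that no longer depend on the first index. Repeating this step in each coordinate proves (\ref{eq:holder}).

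Expanding $\Phi_{\bt}(g+g')$ and applying (\ref{eq:holder}) to every term shows that $\Phi_{\bt}^{1/T}$ is subadditive. It is also positively homogeneous, and therefore convex. So is its $T$th power. \qed

\section{Proof of Lemma \ref{lem:weak}}\label{app:weak}

The proof combines the exchangeability argument behind Haussler's packing lemma \cite{Hau} with rejection sampling. A similar combination is used in two-party communication complexity in \cite{JZ}. Let $m$ be given by Fact \ref{fact:sauer}.

\smallskip
\noindent\textbf{Step 1: a symmetric sample.} Draw $x$ from $\mu$. For $i=2,\ldots,k$ in turn, form a block $A_i\in V^m$ whose first entry is $x_i$. Its other entries are independent samples from the conditional distribution of $x_i$ given
\[
Z_i=(x_1,A_2,\ldots,A_{i-1},x_{i+1},\ldots,x_k).
\]
By induction on $i$, the joint law of $x_1$ and $A=(A_2,\ldots,A_k)$ is invariant under permuting the entries of any block.

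For $\alpha\in[m]^{k-1}$, let $\xi_\alpha=1_G(x_1,A_\alpha)$. Thus $\xi_{(1,\ldots,1)}=1_G(x)$. By the chain rule and Fact \ref{fact:sauer},
\[
\sum_\alpha\Ent\big(\xi_\alpha\mid A,(\xi_{\alpha'})_{\alpha'\neq\alpha}\big)\leq\Ent\big((\xi_\alpha)_\alpha\mid A\big)\leq m^{k-1}/4.
\]
The summands are equal by symmetry, so each is at most $1/4$. The binary entropy of $u\leq 1/2$ is at least $2u$. Hence some function $f$ of $A$ and the bits $\xi_\alpha$ with $\alpha\neq(1,\ldots,1)$ equals $1_G(x)$ with probability at least $7/8$.

\smallskip
\noindent\textbf{Step 2: short descriptions of the samples.} The Kullback--Leibler divergence of $\mu$ from the uniform distribution is at most $\log\Lambda$. By the chain rule, forming a block multiplies the divergence of the whole sample by at most $m$.

Let $\nu$ be the density, relative to the uniform distribution on $V$, of $x_i$ given $Z_i$. We take $\nu=1$ at values of $Z_i$ which have probability zero. A new entry $u$ of $A_i$ then satisfies $\E\log\nu(u)\leq L:=m^k\log\Lambda$. The negative part of $\log\nu(u)$ has expectation at most $1$. So if $J\geq 1$ and $\Lambda'=2^{J(L+1)}$, then
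\begin{equation}\label{eq:tail}
\Pr[\nu(u)>\Lambda']\leq 1/J.
\end{equation}

For each new entry, prepare a separate list of $\lceil J\Lambda'\rceil$ independent uniformly random pairs $(u,\theta)\in V\times[0,1]$. Instead of sampling the entry from $\nu$, take the first $u$ in its list with $\theta\leq\nu(u)/\Lambda'$, or the first $u$ in the list if there is none. The selected vertex has density at least $(1-\exp(-J))\min\{\nu,\Lambda'\}$.

Compare the two processes one entry at a time, using (\ref{eq:tail}). The law of $(x,A)$ changes by at most $km(1/J+\exp(-J))$ in total variation. Choose $J=J(k,m)$ so that this is at most $1/8$. Then $f$ errs with probability at most $1/4$. Fix lists for which this remains true when $x$ is drawn from $\mu$.

\smallskip
\noindent\textbf{Step 3: the partition.} For $i=2,\ldots,k$, record in binary the list positions of the new entries of $A_i$. These depend only on $Z_i$, and so are determined by the earlier bits and the coordinates other than $x_i$.

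Next record each $\xi_\alpha$ with $\alpha\neq(1,\ldots,1)$. Such a transversal uses a new entry of some block $A_i$, so $\xi_\alpha$ is determined by the earlier bits and the coordinates other than $x_i$.

Finally record the value of $f$, which is determined by the earlier bits and the coordinates other than $x_1$.

This is a cylinder partition of depth $O(km\log(J\Lambda')+m^{k-1})=O_{k,s}(\log\Lambda)$. Let $Y$ be the set on which its last bit is $1$. \qed

\begin{thebibliography}{99}

\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov, \emph{Tur\'an numbers of bipartite graphs and related Ramsey-type questions}, Combin. Probab. Comput. \textbf{12} (2003), 477--494.

\bibitem{BFS} D. Brada\v{c}, J. Fox and B. Sudakov, \emph{Lower bounds for Ramsey numbers of bounded degree hypergraphs}, preprint, 2025.

\bibitem{BE} S. A. Burr and P. Erd\H{o}s, \emph{On the magnitude of generalized Ramsey numbers for graphs}, Infinite and Finite Sets, Vol. I, North-Holland, 1975.

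\bibitem{CPT} A. Chernikov, D. Palac\'in and K. Takeuchi, \emph{On $n$-dependence}, Notre Dame J. Form. Log. \textbf{60} (2019), 195--214.

\bibitem{CT} A. Chernikov and H. Towsner, \emph{Hypergraph regularity and higher arity VC-dimension}, arXiv:2010.00726.

\bibitem{CFS09} D. Conlon, J. Fox and B. Sudakov, \emph{Ramsey numbers of sparse hypergraphs}, Random Structures Algorithms \textbf{35} (2009), 1--14.

\bibitem{CFS11} D. Conlon, J. Fox and B. Sudakov, \emph{Large almost monochromatic subsets in hypergraphs}, Israel J. Math. \textbf{181} (2011), 423--432.

\bibitem{ER} P. Erd\H{o}s and R. Rado, \emph{Combinatorial theorems on classifications of subsets of a given set}, Proc. London Math. Soc. (3) \textbf{2} (1952), 417--439.

\bibitem{FSSZZ} J. Fox, M. Sankar, M. Simkin, T. Zhou and Y. Zhou, \emph{Ramsey and Tur\'an numbers of sparse hypergraphs}, preprint, 2024.

\bibitem{FS} J. Fox and B. Sudakov, \emph{Density theorems for bipartite graphs and related Ramsey-type results}, Combinatorica \textbf{29} (2009), 153--196.

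\bibitem{Hat} H. Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. \textbf{175} (2010), 125--150.

\bibitem{Hau} D. Haussler, \emph{Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension}, J. Combin. Theory Ser. A \textbf{69} (1995), 217--232.

\bibitem{Imp} R. Impagliazzo, \emph{Hard-core distributions for somewhat hard problems}, Proc. 36th FOCS (1995), 538--545.

\bibitem{JZ} R. Jain and S. Zhang, \emph{New bounds on classical and quantum one-way communication complexity}, Theoret. Comput. Sci. \textbf{410} (2009), 2463--2477.

\bibitem{KS} A. Kostochka and B. Sudakov, \emph{On Ramsey numbers of sparse graphs}, Combin. Probab. Comput. \textbf{12} (2003), 627--641.

\bibitem{Lee} C. Lee, \emph{Ramsey numbers of degenerate graphs}, Ann. of Math. \textbf{185} (2017), 791--829.

\bibitem{Mub} D. Mubayi, \emph{Large blow-ups of uniform hypergraphs}, arXiv:2611.33108.

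\bibitem{TW} C. Terry and J. Wolf, \emph{A localized packing lemma for sets of bounded $\VC_2$-dimension}, arXiv preprint, November 2026.

\end{thebibliography}

\end{document}
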